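\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bq}{\mathbf q}
\newcommand{\bm}{\mathbf m}
\newcommand{\bt}{\mathbf t}
\newcommand{\dg}{\mathrm d_{\mathrm{gr}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Small separators in random quadrangulations with spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a random planar quadrangulation with $n$ faces, weighted by the partition function of an arbitrary nearest-neighbour spin system with finitely many states. Hard constraints are allowed, and nothing is assumed about the temperature. We prove that, up to logarithmic factors, this quadrangulation can be cut into pieces of size $r$ by deleting $nr^{-3/4}$ vertices, simultaneously for all $r$. It also has treewidth at most $n^{1/4}$ and lies within Gromov--Hausdorff distance $n^{1/4}$ of a tree. These are the exponents of the Brownian map, which are therefore extremal among all spin systems.
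\end{abstract}

\section{Introduction}

The Brownian map is expected to describe the large-scale geometry of many random planar graphs whose law is given by local rules. This has been confirmed for a growing list of models, each of which can be counted exactly or compared with a model that can. In the present article, we obtain geometric bounds that need no exact solution. They hold for quadrangulations coupled to an arbitrary spin system, in all of its phases.

A planar map is a finite connected multigraph drawn on the sphere without crossings, up to orientation-preserving homeomorphisms. The degree of a vertex or a face is its number of corners, and a quadrangulation is a planar map all of whose faces have degree $4$. Our maps are rooted at an oriented edge, or equivalently at a corner. We write $\mathcal Q_n$ for the set of rooted quadrangulations with $n$ faces, $V(\bq)$ for the vertex set of $\bq$, and $\dg$ for the graph distance.

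Le Gall \cite{LG} and Miermont \cite{Mi} proved that a uniform element of $\mathcal Q_n$, with distances multiplied by a constant times $n^{-1/4}$, converges to the Brownian map in the Gromov--Hausdorff sense. Beltran and Le Gall \cite{BLG} asked what becomes of this result when the map is subject to local constraints, and showed that it persists when vertices of degree $1$ are forbidden. Other constraints have since been treated, see in particular \cite{AA,St}. The proofs go through an explicit coding by labeled trees, or through a comparison with a model that has one. Neither is available for a general local interaction, and critical interactions are in fact expected to change the limit.

In this work, we ask what remains true for all interactions. A \emph{spin system} consists of a finite set $S$, weights $\nu:S\to(0,\infty)$, and a symmetric function $J:S\times S\to[0,\infty)$ that is not identically zero. For $\bq\in\mathcal Q_n$ and $\sigma:V(\bq)\to S$, we set
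\[
W(\bq,\sigma)=\prod_{v\in V(\bq)}\nu(\sigma_v)\prod_{\text{edges }uv}J(\sigma_u,\sigma_v),
\qquad Z_n=\sum_{\bq\in\mathcal Q_n}\sum_\sigma W(\bq,\sigma).
\]
Quadrangulations are bipartite, so $Z_n>0$. We let $(\bq_n,\sigma_n)$ have law $W/Z_n$.

This framework contains the ferromagnetic and antiferromagnetic Ising and Potts models in any field, any number of independent copies of these, proper colourings and the hard-core model. It contains quadrangulations mapped homomorphically to $\mathbb Z^d$, since such maps are the lifts of homomorphisms to $(\mathbb Z/6\mathbb Z)^d$. Taking $J(s,r)=a_sa_r$ gives the weight $\sum_s\nu(s)a_s^k$ to each vertex of degree $k$.

Recall that a \emph{tree-decomposition} of a graph is a tree whose nodes carry sets of vertices, called bags, with two properties. Each edge has both ends in some bag, and the nodes whose bag contains a given vertex form a nonempty subtree. The treewidth is the least possible size of the largest bag, minus one.

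\begin{theorem}\label{main}
Fix a spin system and $A>0$. There is a constant $C$ such that, for all large $n$, the following properties hold with probability at least $1-n^{-A}$.
\begin{enumerate}
\item[\rm(i)] For every $r\in[1,n]$, one can delete at most $nr^{-3/4}(\log n)^C$ vertices of $\bq_n$ so that every remaining connected component has at most $r$ vertices.
\item[\rm(ii)] The graph $\bq_n$ has a tree-decomposition in which the size and the $\dg$-diameter of every bag are at most $n^{1/4}(\log n)^C$.
\item[\rm(iii)] There are a finite tree $\bt$ and a surjection $\pi:V(\bq_n)\to V(\bt)$ such that, for all $u,v\in V(\bq_n)$,
\[
\dg^{\bt}(\pi(u),\pi(v))\le \dg^{\bq_n}(u,v)\le \dg^{\bt}(\pi(u),\pi(v))+n^{1/4}(\log n)^C .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\varepsilon>0$ and $a_n\ge n^{1/4+\varepsilon}$. For every spin system, every subsequential limit in distribution of $(V(\bq_n),a_n^{-1}\dg)$ for the Gromov--Hausdorff topology is almost surely a real tree.
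\end{corollary}

For a general planar graph, the theorem of Lipton and Tarjan \cite{LT1,LT2} gives (i) with $O(nr^{-1/2})$ vertices, and the square grid shows that this is optimal. Theorem~\ref{main} replaces the Euclidean exponent $1/2$ by the Brownian exponent $3/4$, at all scales. The exponents cannot be improved, because the uniform quadrangulation is the case where $S$ has one element. In that case the error in (iii) cannot be $o(n^{1/4})$, since the Brownian map is homeomorphic to the sphere \cite{LGP}, and (i) matches the isoperimetric bounds of Le Gall and Leh\'ericy \cite{LGL} and Leh\'ericy \cite{Le}.

The last two papers are the closest earlier work that we know of, and they concern uniform quadrangulations only. For maps coupled to matter, physicists predict either a Liouville quantum gravity surface or a tree-like phase \cite{ADJ}. For spin systems the Liouville parameter should be at least $\sqrt{8/3}$, and the dimension is then at least $4$ \cite{DG}. Limits of both kinds were recently announced for the self-dual Fortuin--Kasteleyn maps \cite{O1,O2}, which have an exact coding by walks. Theorem~\ref{main} proves a feature common to the two scenarios, without deciding which one occurs. To our knowledge, nothing better than the Lipton--Tarjan bound was known for a general spin system.

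Our result is one-sided, and it falls short of a universality theorem. We do not prove convergence to the Brownian map for any new model. No matching lower bound can be expected in this generality, because of the tree-like phases. We also stress that constraints on vertex degrees, including that of \cite{BLG}, are in general not spin systems in the above sense. It would be very interesting to know whether the estimate $Z_n\asymp\rho^nn^{-5/2}$ alone implies convergence to the Brownian map.

Let us say a word about the method. We give independent exponential lengths to the edges, as Ambj\o rn and Budd \cite{AB} did for cubic maps, and we apply Mullin's bijection \cite{Mu,Be} to the tree of geodesics from the root. The model becomes a sum over paths, governed by a self-adjoint operator. This is a form of reflection positivity, a classical tool for spin systems on a fixed lattice \cite{FILS}. A second self-adjoint operator governs the distances along a branch of the dual tree. We apply the Gaussian bound of Carne and Varopoulos \cite{Ca,Va} to each of them, and the two square roots that result make up the exponent $1/4$. In particular, a loop made of two geodesics that encloses area $a$ has length at most about $a^{1/4}$ (Lemma~\ref{short}).

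The paper is organized as follows. Section~\ref{s2} introduces the geodesic tree and its dual, and states the key theorem, which gives H\"older bounds for their coding functions. Section~\ref{s3} derives Theorem~\ref{main} from these bounds by a deterministic argument. The key theorem is proved in Section~\ref{s4}.

\section{Geodesic trees and quadrangulations}\label{s2}

\subsection{Tutte's bijection}

Colour the vertices of $\bq\in\mathcal Q_n$ properly in black and white, with a black root vertex, and draw in each face the diagonal joining the two black corners. These diagonals form a planar map $\bm$ with $n$ edges. The vertices of $\bm$ are the black vertices of $\bq$, its faces correspond to the white vertices, and its corners correspond to the edges of $\bq$. Degrees are preserved, and the root edge of $\bq$ gives a root corner of $\bm$. This is Tutte's bijection from $\mathcal Q_n$ onto the set of rooted maps with $n$ edges.

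A spin configuration now gives a spin to each vertex and each face of $\bm$. Its weight, which we denote by $W(\bm,\sigma)$, has a factor $\nu$ for each vertex and each face, and a factor $J(\sigma_v,\sigma_f)$ for each corner of a vertex $v$ in a face $f$.

Let $\bm_n$ be the map associated with $\bq_n$. Given $(\bm_n,\sigma_n)$, we assign to the edges of $\bm_n$ independent exponential \emph{lengths} $\omega_e$ with mean $1$, and we view each edge as a segment of that length. Lengths, distances and geodesics in $\bm_n$ will always refer to $\omega$. The law of $(\bm_n,\sigma_n,\omega)$ is invariant under re-rooting at a uniform corner. Hence
\begin{equation}\label{reroot}
\mathbb P(\text{a property fails for some choice of the root corner})\le 2n\,\mathbb P(\text{it fails for the actual root}).
\end{equation}

\subsection{The geodesic tree and its dual}\label{s22}

Let $o$ be the root vertex of $\bm_n$, and let $h(v)$ be the distance from $o$ to $v$. Almost surely, geodesics between vertices are unique. Those starting from $o$ form a spanning tree $\tau$. We call the edges not in $\tau$ \emph{chords}. The \emph{height} of a chord $e$ with ends $v,v'$ is
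\[
y(e)=\tfrac12\bigl(h(v)+h(v')+\omega_e\bigr),
\]
which is the largest distance from $o$ to a point of $e$. The edges dual to the chords form a spanning tree $\tau^*$ of the dual map, which we root at the face of the root corner. We identify each chord with its dual edge.

The contour exploration of $\tau$ visits the corners of $\bm_n$ in an order $c_0,c_1,\dots,c_{2n}=c_0$, starting from the root corner. At each step, it either follows an edge of $\tau$ and stays in the same face, or crosses a chord and stays at the same vertex. We write $v_u$ and $f_u$ for the vertex and the face of $c_u$, and $H_u$ for the generation of $f_u$ in $\tau^*$.

Each chord $e$ closes a simple cycle $C(e)$ with $\tau$. This cycle consists of $e$ and two geodesics issued from a vertex $w(e)$, the most recent common ancestor of the ends of $e$. We call $w(e)$ the \emph{base} of $e$. The \emph{inside} of $e$ is the side of $C(e)$ that does not contain the root corner. Its faces form the subtree of $\tau^*$ cut off by $e$. Its corners are the $c_u$ with $u$ in an integer interval $I(e)=[a(e),b(e)]$, and the ends of $e$ are $v_{a(e)}$ and $v_{b(e)}$. We will use two simple facts.
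\begin{itemize}
\item[(F1)] A vertex lies on $C(e)$ if and only if it has corners both inside and outside $e$.
\item[(F2)] The vertices $v_u$, $u\in I(e)$, are descendants of $w(e)$ in $\tau$, and $w(e)$ is one of them.
\end{itemize}
To see (F2), note that the path of $\tau$ from a vertex inside $e$ to $o$ has to meet $C(e)$.

If $c$ is a corner of the root vertex $o$, its \emph{profile} is the sequence of the heights of the chords crossed by the path of $\tau^*$ from the root face to the face of $c$. The next lemma reduces the study of an arbitrary chord to that of a profile.

\begin{lemma}\label{source}
Let $e$ be a chord with base $w$, and let $u\in I(e)$ be such that $v_u=w$. Let $e=e_1,\dots,e_k$ be the chords crossed by the path of $\tau^*$ that enters the inside of $e$ and ends at $f_u$. If the map is re-rooted at a corner of $w$ outside $e$, then the profile of $c_u$ ends with $y(e_1)-h(w),\dots,y(e_k)-h(w)$.
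\end{lemma}

\begin{proof}
For every descendant $v$ of $w$, the geodesic from $w$ to $v$ is the path in $\tau$. So the geodesic tree $\tau_w$ from $w$ contains the subtree of $\tau$ spanned by these descendants, and it contains no other edge between two of them. By (F2), the trees $\tau$ and $\tau_w$ therefore have the same edges on $C(e)$ and inside $e$, and the heights of the chords there differ by $h(w)$. The path of the new dual tree from the new root face to $f_u$ can cross $C(e)$ only through $e$. It then continues along $e_2,\dots,e_k$.
\end{proof}

\subsection{H\"older bounds for coding functions}

The following theorem contains all the probability that we need.

\begin{theorem}\label{key}
Fix a spin system and $A>0$. There is a constant $K$ such that, with $D=K\log n$ and for all large $n$, the following properties hold with probability at least $1-n^{-A}$.
\begin{enumerate}
\item[\rm(a)] Every vertex and every face of $\bm_n$ has degree at most $D$, and every edge has length at most $D$. Every simple path of length $x$ has at most $8D(x+1)$ edges.
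\item[\rm(b)] For all $u,v\in\{0,\dots,2n\}$, we have $|H_u-H_v|\le D\,|u-v|^{1/2}$.
\item[\rm(c)] For every choice of the root corner, the profile $(y_1,\dots,y_p)$ of every corner of the root vertex satisfies $|y_i-y_j|\le 2D^3|i-j|^{1/2}$ for all $i,j$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{key} in Section~\ref{s4}. Let us record a consequence of (a):
\begin{equation}\label{face}
\text{any two points on the boundary of a face of $\bm_n$ are at distance at most $D^2$.}
\end{equation}
In particular, under (a), every profile satisfies
\begin{equation}\label{regular}
y_1\le D^2,\qquad y_p\le D^2,\qquad |y_{i+1}-y_i|\le D^2\quad\text{for }1\le i<p.
\end{equation}

\section{Proof of the main theorem}\label{s3}

In this section, we argue on the event of Theorem~\ref{key}. We write $x\lesssim y$ when $x\le(\log n)^Cy$ for a constant $C$ that depends only on the spin system and on $A$. We identify $C(e)$ with its vertex set. Our first lemma says that a geodesic loop is short unless it encloses a large area.

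\begin{lemma}\label{short}
Let $e$ be a chord and $r\ge1$. Suppose that $v_u=w(e)$ for some $u\in I(e)$ within distance $r$ of $a(e)$ or $b(e)$. Then
\[
y(e)-h(w(e))\lesssim r^{1/4}\qquad\text{and}\qquad \#C(e)\lesssim r^{1/4}.
\]
In particular, these bounds hold for every chord with $r=\#I(e)$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ be as in Lemma~\ref{source}. Since $H_{a(e)}=H_{b(e)}$, property (b) gives $k=H_u-H_{a(e)}+1\lesssim r^{1/2}$. By Lemma~\ref{source}, property (c) and \eqref{regular},
\[
y(e)-h(w(e))\le D^2+2D^3k^{1/2}\lesssim r^{1/4}.
\]
Each of the two geodesics that make up $C(e)$ has length at most $y(e)-h(w(e))$, so (a) gives the second bound. The last assertion follows from (F2).
\end{proof}

To treat small values of $r$ in Theorem~\ref{main}(i), we need a relative version of this estimate. Two long cycles separated by a small area must almost coincide.

\begin{lemma}\label{nested}
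Let $e'\ne e$ be a chord inside $e$, and suppose that $\#(I(e)\setminus I(e'))\le r$. Then $\#(C(e)\setminus C(e'))\lesssim r^{1/4}$.
\end{lemma}

\begin{proof}
Put $w=w(e)$. If $w$ is visited at a time of $I(e)\setminus I(e')$, Lemma~\ref{short} applies. Otherwise $v_u=w$ for some $u\in I(e')$. By (F2), each of $w$ and $w(e')$ is then a descendant of the other, so $w(e')=w$.

Let $e_1,\dots,e_k$ be as in Lemma~\ref{source}. We have $e'=e_j$ with $j=H_{a(e')}-H_{a(e)}+1\lesssim r^{1/2}$, by (b). Hence, by Lemma~\ref{source} and (c),
\begin{equation}\label{spine}
|y(e_i)-y(e)|\lesssim r^{1/4}\qquad\text{for }1\le i\le j.
\end{equation}
We claim that
\begin{equation}\label{claim}
y(e)-h(v_s)\lesssim r^{1/4}\qquad\text{for }a(e)\le s\le a(e').
\end{equation}
Since $v_{a(e')}=v_{a(e')-1}$, we may assume that $s<a(e')$. Let $g$ be the last ancestor of $f_s$ on the path of $\tau^*$ from $e$ to $e'$. The face $g$ lies between $e_i$ and $e_{i+1}$ for some $i<j$.
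\begin{itemize}
\item If $f_s=g$, then $h(v_s)\ge y(e_i)-D^2$ by \eqref{face}.
\item Otherwise $s\in I(e'')$ for a chord $e''$ incident to $g$ with $I(e'')\subset I(e)\setminus I(e')$. Then $h(v_s)\ge h(w(e''))$ by (F2). Moreover $y(e'')-h(w(e''))\lesssim r^{1/4}$ by Lemma~\ref{short}, and $y(e'')\ge y(e_i)-D^2$ by \eqref{face}.
\end{itemize}
In both cases \eqref{claim} follows from \eqref{spine}.

Let $z$ be the most recent common ancestor of $v_{a(e)}$ and $v_{a(e')}$. It is a descendant of $w$, and it is visited between times $a(e)$ and $a(e')$. Consider the geodesic from $w$ to $v_{a(e)}$. Its part from $w$ to $z$ lies on $C(e')$. The remaining part has length at most $y(e)-h(z)$, so by \eqref{claim} and (a) it has $\lesssim r^{1/4}$ vertices. The geodesic from $w$ to $v_{b(e)}$ is treated in the same way, using the times between $b(e')$ and $b(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
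For a face $f$ of $\bm_n$, let $\partial f$ be the set of vertices incident to $f$. We also view $f$ as a white vertex of $\bq_n$, whose neighbours are the elements of $\partial f$.

\medskip\noindent\emph{Proof of} (i). For $r<2$ we delete all vertices. So it is enough to obtain, for each $r\in[1,n]$, components with at most $2r$ vertices.

Give each face a mass equal to its degree, so that the total mass is $2n$. As long as some face has a subtree in $\tau^*$ of mass greater than $r$, mark such a face of maximal generation and remove its subtree. At most $2n/r$ faces are marked. Let $\mathcal F$ be the smallest set of faces that contains the marked faces and the root face, and is stable under taking most recent common ancestors. Then $\#\mathcal F\le 4n/r+2$.

Every component $\mathcal R$ of $\tau^*\setminus\mathcal F$ has mass at most $r$. It is joined to $\mathcal F$ by one chord leading towards the root, and by at most one other chord. Indeed, two other chords would lead to two faces of $\mathcal F$ whose most recent common ancestor is in $\mathcal R$.

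Let $\mathcal E$ be the set of chords incident to a face of $\mathcal F$, so that $\#\mathcal E\le D\,\#\mathcal F$. We delete from $\bq_n$ the set
\[
X=\mathcal F\cup\bigcup_{f\in\mathcal F}\partial f\cup\bigcup_{e\in\mathcal E}C(e).
\]
To bound its size, let $N(e)$, for $e\in\mathcal E$, be the set of vertices of $C(e)$ that lie on no cycle $C(e')$ with $e'\in\mathcal E\setminus\{e\}$ inside $e$. The sets $N(e)$ cover $\bigcup_{e\in\mathcal E}C(e)$. Let $f$ be the face incident to $e$ on the inside.
\begin{itemize}
\item If $f\in\mathcal F$, all chords leading from $f$ to its children are in $\mathcal E$. By (F1) we get $N(e)\subset\partial f$, so $\#N(e)\le D$.
\item If $f\notin\mathcal F$, let $\mathcal R$ be its component. If $e$ is the only chord joining $\mathcal R$ to $\mathcal F$, then $\#I(e)\le r$. If there is a second one $e'$, then $\#(I(e)\setminus I(e'))\le r$. By Lemma~\ref{short} or Lemma~\ref{nested}, we get $\#N(e)\lesssim r^{1/4}$.
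\end{itemize}
Therefore $\#X\lesssim (n/r)\,r^{1/4}=nr^{-3/4}$.

Finally, let $v\notin X$ be a black vertex. It is incident to no face of $\mathcal F$, and by (F1) no chord of $\mathcal E$ separates two of its faces in $\tau^*$. So all the faces incident to $v$ belong to one component $\mathcal R$. It follows that each component of $\bq_n\setminus X$ is contained in $\mathcal R\cup\bigcup_{f\in\mathcal R}\partial f$ for some $\mathcal R$. This set has at most $2r$ elements.

\medskip\noindent\emph{Proof of} (ii). We use the classical decomposition of a planar graph along fundamental cycles. To each node $f$ of $\tau^*$ we attach the bag
\[
B_f=\{f\}\cup\partial f\cup\bigcup_{\text{chords $e$ incident to $f$}}C(e).
\]
Each edge of $\bq_n$ has both ends in some $\{f\}\cup\partial f$, and each white vertex lies in exactly one bag. For a black vertex $v$, consider the smallest subtree of $\tau^*$ containing the faces incident to $v$. By (F1), its edges are the chords $e$ with $v\in C(e)$. So its nodes are exactly the faces $f$ with $v\in B_f$, and we do have a tree-decomposition.

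By (a) and Lemma~\ref{short}, $\#B_f\lesssim n^{1/4}$. The two ends of an edge of $\bm_n$ are at graph distance at most $2$ in $\bq_n$. Hence $B_f$ also has $\dg$-diameter $\lesssim n^{1/4}$.

\medskip\noindent\emph{Proof of} (iii). This follows from (ii) by the layering construction of \cite{BCD,DoG}, which we recall. Let $\lambda$ be the largest diameter of a bag, and call $\dg(o,v)$ the level of $v$. Say that two vertices of the same level $k$ are equivalent if they are joined by a path of $\bq_n$ that stays at levels at least $k$. Let $\pi$ be the projection onto the set of classes, and let $\bt$ be the graph in which two classes are adjacent when they contain adjacent vertices. Each class of level $k\ge1$ is adjacent to exactly one class of level $k-1$, so $\bt$ is a tree. The first inequality in (iii) is clear.

For the second one, follow shortest paths from $u$ and from $v$ towards $o$, until they reach the class that is the most recent common ancestor of $\pi(u)$ and $\pi(v)$. We see that it suffices to bound the diameter of each class by $3\lambda$.

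So let $u$ and $v$ be equivalent, of level $k$. Choose three nodes whose bags contain $o$, $u$ and $v$. The bag at their median meets every path joining two of these three vertices. In particular it contains a vertex of level at least $k$, so all its vertices have level at least $k-\lambda$. Since it meets shortest paths from $o$ to $u$ and from $o$ to $v$, it lies within distance $\lambda$ of both $u$ and $v$. Thus $\dg(u,v)\le3\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (iii), the Gromov--Hausdorff distance from $(V(\bq_n),a_n^{-1}\dg)$ to the set of compact real trees tends to $0$ in probability. This set is closed \cite{EPW}.
\end{proof}

\section{The bounds on coding functions}\label{s4}

We now prove Theorem~\ref{key}. Since $Z_n$ is bounded above and below by exponentials, the constant $\rho=\limsup Z_n^{1/n}$ is positive and finite. We set
\[
z_n=\rho^{-n}Z_n\quad(n\ge1),\qquad z_0=\Bigl(\sum_{s\in S}\nu(s)\Bigr)^2,\qquad \nu_*=\min_{s\in S}\nu(s).
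\]
In this section, $c$ and $C$ denote positive constants that depend only on the spin system.

\subsection{A transfer operator}

A \emph{stack} is a sequence $\xi=(s_0,x_1,s_1,\dots,x_j,s_j)$ with $j\ge0$, $s_i\in S$ and $x_i>0$. We call $|\xi|=j$ its depth, $s_0$ its bottom spin, $s_j$ its top spin, and the pairs $(x_i,s_i)$ its entries. We put $h(\xi)=x_1+\dots+x_j$. The set $\mathcal X$ of all stacks is equipped with the measure that integrates each spin against $\nu$ and each real variable against Lebesgue measure.

A \emph{state} is a pair $(\xi,\beta)\in\mathcal X\times\mathcal X$, made of a \emph{vertex stack} and a \emph{face stack}. Fix a parameter $t>0$. From a state whose top spins are $s$ and $r$ respectively, we allow the following moves.
\begin{itemize}
\item Push an entry $(\ell,s')$ on $\xi$, with weight $\sqrt t\,e^{-\ell/2}\sqrt{J(s,r)J(s',r)}$.
\item Push an entry $(y,r')$ on $\beta$, with weight $\sqrt{2t}\,e^{-(y-h(\xi))}\one_{\{y>h(\xi)\}}\sqrt{J(s,r)J(s,r')}$.
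\item Pop the last entry of one of the two stacks, with the same weight as the reverse push.
\end{itemize}
A \emph{path} of duration $a$ is a sequence $(x_0,\dots,x_a)$ of states in which consecutive terms differ by a move. It is determined by the types of its moves, its initial state and the entries that it pushes. We define a measure $\Pi_a$ on paths by summing over the types, integrating the other variables, and multiplying by the weights of the moves. Each entry that occurs in a path is integrated exactly once, so $\Pi_a$ is invariant under time reversal.

Each kind of push defines an operator on $L^2(\mathcal X\times\mathcal X)$. Its value on $f$ at a given state is the value of $f$ at the state before the push, multiplied by the weight, or $0$ if the relevant stack has depth $0$. These two operators are bounded, because the squared weight has a uniformly bounded integral over the new entry. Let $T=T_t$ be the sum of these operators and their adjoints. Then $T$ is bounded, self-adjoint and positivity preserving, and
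\begin{equation}\label{paths}
\la g,T^af\ra=\int f(x_0)\,g(x_a)\,\mathrm d\Pi_a .
\end{equation}
Call a state \emph{empty} if both stacks have depth $0$, and let $\Omega$ be the indicator of the empty states, so that $\|\Omega\|^2=z_0$. A path is \emph{closed} if it starts and ends at an empty state.

\begin{lemma}\label{mullin}
For $n\ge1$, the contour exploration identifies the restriction of $\Pi_{2n}$ to closed paths with the measure
\[
t^n\,W(\bm,\sigma)\prod_e e^{-\omega_e}\,\mathrm d\omega_e
\]
on rooted maps with $n$ edges equipped with spins and lengths. At time $u$, the vertex stack lists the spins and lengths along the path of $\tau$ from $o$ to $v_u$. The face stack lists the spins and the heights of the chords along the path of $\tau^*$ from the root face to $f_u$. In particular,
\begin{equation}\label{moment}
\|T^n\Omega\|^2=\la\Omega,T^{2n}\Omega\ra=t^nZ_n .
\end{equation}
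\end{lemma}

\begin{proof}
The possible sequences of move types in a closed path are the shuffles of two well-parenthesized words. By Mullin's bijection \cite{Mu,Be}, they correspond through the contour exploration to rooted maps $\bm$ with $n$ edges and a distinguished spanning tree $\tau$, which for the moment is arbitrary. Fix $(\bm,\tau)$. The variables of the path are a spin for each vertex and each face, a length $\omega_e$ for each edge of $\tau$, and a number $y(e)$ for each edge not in $\tau$. Let $h(v)$ be the length of the path of $\tau$ from $o$ to $v$.

Each spin carries one factor $\nu$. Each corner receives a factor $\sqrt J$ from each of the two adjacent moves. An edge of $\tau$ is traversed twice and contributes $te^{-\omega_e}\mathrm d\omega_e$. An edge $e\notin\tau$ with ends $v,v'$ is crossed once at each end. With $\omega_e=2y(e)-h(v)-h(v')$, it contributes
\[
2t\,e^{-(y(e)-h(v))-(y(e)-h(v'))}\,\one_{\{y(e)>h(v)\vee h(v')\}}\,\mathrm dy(e)
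=t\,e^{-\omega_e}\,\one_{\{\omega_e>|h(v)-h(v')|\}}\,\mathrm d\omega_e .
\]
For almost every $\omega$, the inequalities $\omega_e>|h(v)-h(v')|$ hold for all $e\notin\tau$ if and only if $\tau$ is the geodesic tree. So the indicators disappear when we sum over $\tau$.
\end{proof}

\subsection{A lower bound on the partition function}

To pass from weights to probabilities, we need to know that $z_n$ decays at most polynomially. The idea is that a portion of a path that does not dig into the vertex stack can be turned into a path that starts from an empty state.

Let $\mathcal P_a$ be the set of paths of duration $a$ along which the depth of the vertex stack never falls below its initial value. Let $R_a$ be the operator obtained by restricting the integral in \eqref{paths} to $\mathcal P_a$.

\begin{lemma}\label{bend}
We have $\|R_a\|\le \nu_*^{-1}(a+1)^3\,\|T^a\Omega\|$.
\end{lemma}

\begin{proof}
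Fix $i,j,l\in\{0,\dots,a\}$. Consider the paths of $\mathcal P_a$ such that, relative to the initial depths, the depth of the face stack has minimum $-i$ and final value $j-i$, and the depth of the vertex stack has final value $l$. It suffices to bound the norm of the corresponding part $R$ of $R_a$ by $\nu_*^{-1}\|T^a\Omega\|$.

Let $\xi$ be the initial vertex stack of such a path, and let $\beta$ be the part of the initial face stack that is never popped. Denote their top spins by $s$ and $r$. The initial state consists of $\zeta=(\xi,\beta)$ together with a list $\mathsf u$ of $i$ further entries on the face stack. The final state consists of $\zeta$ together with a list $\mathsf v$ of $l$ further entries on the vertex stack and $j$ on the face stack.

We transform the path as follows.
\begin{itemize}
\item Start from the empty state whose two spins are the initial top spins.
\item Replace each of the $i$ pops that bring the face stack to a new minimum by a push. If the pop removed an entry with real coordinate $y$ and uncovered a spin $r'$, push $(y,r')$ instead.
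\item Subtract $h(\xi)$ from the real coordinates of all face entries.
\end{itemize}
The weight of a move depends only on the top spins before and after it and on $\ell$ or $y-h$, so all weights are unchanged. The shifted coordinates are positive whenever the weight is not zero, because the path belongs to $\mathcal P_a$.

For fixed $\zeta$, this is a measure-preserving bijection onto a set of paths from an empty state. This set consists of the paths that end with depths $l$ and $i+j$, have bottom vertex spin $s$, and have spin $r$ at depth $i$ in the final face stack. To invert it, turn the pushes of the first $i$ entries of the final face stack back into pops. The final state of the new path is an injective function of $(s,r,\mathsf u,\mathsf v)$, obtained by rearranging and translating coordinates. Let $k_\zeta(\mathsf u,\mathsf v)$ be the value of $T^a\Omega$ at this state, or $0$ if a shifted coordinate is not positive. Then
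\[
\la g,Rf\ra=\int\mathrm d\zeta\iint k_\zeta(\mathsf u,\mathsf v)\,f(\zeta,\mathsf u)\,g(\zeta,\mathsf v)\,\mathrm d\mathsf u\,\mathrm d\mathsf v,
\qquad
\nu(s)\nu(r)\iint k_\zeta^2\,\mathrm d\mathsf u\,\mathrm d\mathsf v\le\|T^a\Omega\|^2 .
\]
As $i,j,l$ are fixed, the maps sending $(\zeta,\mathsf u)$ to the initial state and $(\zeta,\mathsf v)$ to the final state are injective and preserve measure. Applying the Cauchy--Schwarz inequality first in $(\mathsf u,\mathsf v)$ and then in $\zeta$, we get $|\la g,Rf\ra|\le\nu_*^{-1}\|T^a\Omega\|\,\|f\|\,\|g\|$.
\end{proof}

\begin{proposition}\label{poly}
The sequence $(z_n)_{n\ge0}$ is nonincreasing, and $z_n\ge cn^{-14}$ for $n\ge1$. Moreover $\|T_t\|=\sqrt{t\rho}$.
\end{proposition}

\begin{proof}
Since $T_t$ is proportional to $\sqrt t$, we may take $t=1/\rho$. By \eqref{moment}, $z_n=\int\lambda^{2n}\mu(\mathrm d\lambda)$, where $\mu$ is the spectral measure of $T$ at $\Omega$. We have $\limsup z_n^{1/n}=1$, so the largest value of $|\lambda|$ on the support of $\mu$ is $1$. Hence $(z_n)$ is nonincreasing and $\|T\|\ge1$.

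Cut a path of duration $2n$ at a time $b$ where the depth of the vertex stack is minimal. The second part belongs to $\mathcal P_{2n-b}$, and the time reversal of the first part belongs to $\mathcal P_b$. So $T^{2n}f\le\sum_{b=0}^{2n}R_{2n-b}R_b^*f$ for every $f\ge0$. One of $b$ and $2n-b$ is at least $n$, and Lemma~\ref{bend} gives
\[
1\le\|T\|^{2n}=\|T^{2n}\|\le\nu_*^{-2}(2n+1)^7\sqrt{z_0z_n}.
\]
This is the lower bound on $z_n$. Since $z_n\le z_0$, letting $n\to\infty$ also gives $\|T\|=1$.
\end{proof}

\subsection{Technical estimates}\label{s43}

From now on we fix $n\ge2$ and take
\[
t=\frac1\rho\Bigl(1-\frac1n\Bigr).
\]
By the \emph{weight} of a set of rooted maps with spins and lengths, of any sizes, we mean its mass for the measures of Lemma~\ref{mullin}. Proposition~\ref{poly} gives $\|T\|<1$ and $t^nZ_n\ge z_n/4$. Therefore, for every event $\mathcal A$,
\begin{equation}\label{toprob}
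\mathbb P\bigl((\bm_n,\sigma_n,\omega)\in\mathcal A\bigr)\le Cn^{14}\times(\text{weight of }\mathcal A).
\end{equation}
We also have
\begin{equation}\label{total}
\sum_{N\ge1}t^NZ_N\le z_0n,\qquad \sum_{N\ge1}2N\,t^NZ_N\le 2z_0n^2 .
\end{equation}

\begin{lemma}\label{degrees}
If $K$ is large enough, then for all large $n$ property {\rm(a)} of Theorem~\ref{key} fails with probability at most $n^{-A}/3$.
\end{lemma}

\begin{proof}
Let $a_k$ be the weight of the maps with at least one edge whose root vertex has degree $k$, and let $A_i=\sum_{k\ge i}a_k$. Consider a configuration of positive weight whose root vertex $o$ has degree at least $i\ge1$. Split $o$ into two vertices joined by a new edge, so that the first one keeps the $i-1$ half-edges that follow the root corner. Give both vertices the spin $\sigma_o$, and root the new map at the corner of the first vertex that follows the new edge. The new root vertex has degree $i$, and we recover the original configuration by contracting the new edge.

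The operation creates one edge, one vertex and two corners. Each new corner carries the same pair of spins as an old one. So the weight is multiplied by at least $x=\nu_*J_*^2/(2\rho)$, where $J_*$ is the smallest positive value of $J$. It follows that $a_i\ge xA_i$, that is, $A_{i+1}\le(1-x)A_i$.

By \eqref{toprob} and \eqref{total}, the root vertex of $\bq_n$ has degree at least $i$ with probability at most $Cn^{15}(1-x)^{i-1}$. The law of $\bq_n$ is invariant under re-rooting at a uniform oriented edge, because $J$ is symmetric. So the probability that some vertex of $\bq_n$ has degree greater than $D$ is at most $Cn^{16}(1-x)^{D-1}$. This covers both the vertices and the faces of $\bm_n$.

Some edge has length greater than $D$ with probability at most $ne^{-D}$. Finally, condition on a map with degrees at most $D$. It has at most $(n+1)D^j$ simple paths with $j$ edges. Each of them has length at most $\theta=j/(e^2D)$ with probability at most $\theta^j/j!\le(eD)^{-j}$. So, outside an event of probability $2(n+1)e^{-D}$, every simple path with $j\ge D$ edges has length greater than $j/(e^2D)$. All these error probabilities are small enough when $K$ is large.
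\end{proof}

We next recall the Carne--Varopoulos bound \cite{Ca,Va} in the form that we need, with Carne's proof. Let $Y$ be a $\sigma$-finite measure space and $\varphi:Y\to\mathbb R$ a measurable function. We say that an operator on $L^2(Y)$ has \emph{range} $\Delta$ if, for every closed interval $I$, it maps functions supported on $\{\varphi\in I\}$ to functions supported on $\{\varphi\in I+[-\Delta,\Delta]\}$.

\begin{lemma}\label{carne}
Let $M$ be a self-adjoint operator on $L^2(Y)$ with range $\Delta$ and $\|M\|\le1$. Let $I$ be a closed interval, $k\ge1$ and $\delta>0$. If $f$ is supported on $\{\varphi\in I\}$ and $g$ on $\{\operatorname{dist}(\varphi,I)\ge\delta\}$, then
\[
|\la g,M^kf\ra|\le2\exp\Bigl(-\frac{\delta^2}{2k\Delta^2}\Bigr)\|f\|\,\|g\| .
\]
\end{lemma}

\begin{proof}
Let $P_j$ be the Chebyshev polynomial defined by $P_j(\cos\theta)=\cos j\theta$, and let $S_k$ be a sum of $k$ independent uniform signs. Then $\lambda^k=\mathbb E[P_{|S_k|}(\lambda)]$. By the spectral theorem, $\|P_j(M)\|\le1$. Moreover $\la g,P_j(M)f\ra=0$ if $j\Delta<\delta$. We conclude with Hoeffding's bound on $\mathbb P(|S_k|\ge\delta/\Delta)$.
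\end{proof}

\subsection{Proof of the H\"older bounds}

We now complete the proof of Theorem~\ref{key}, with $K$ given by Lemma~\ref{degrees}. Note that $e^{-D^2/2}$ decays faster than any power of $n$.

\medskip\noindent\textbf{First step: the dual tree.} The operator $T$ has range $1$ for the function $\varphi(\xi,\beta)=|\beta|$. Fix $0\le u<v\le2n$ and $0\le p\le n$. By Lemma~\ref{mullin}, the weight of the maps with $n$ edges such that $H_u=p$ and $|H_v-p|\ge D\sqrt{v-u}$ is
\[
\bigl\la\one_{\{|\varphi-p|\ge D\sqrt{v-u}\}}T^{2n-v}\Omega,\;T^{v-u}\one_{\{\varphi=p\}}T^u\Omega\bigr\ra .
\]
By Lemma~\ref{carne}, this is at most $2z_0e^{-D^2/2}$. Summing over $u,v,p$ and using \eqref{toprob}, we find that (b) fails with probability at most $Cn^{17}e^{-D^2/2}$.

\medskip\noindent\textbf{Second step: an operator for profiles.} A \emph{marked map} is a rooted map with spins and lengths, together with a marked corner of its root vertex. Put $\Delta=D^2$, and call a marked map \emph{regular} if the profile of the marked corner is nonempty and satisfies \eqref{regular}. In terms of paths, a marked map is a closed path with a marked time at which the vertex stack has depth $0$. The profile is the list of the real coordinates of the face stack at that time.

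Fix the spin $s$ of the root vertex. Let $\mathcal X_s$ be the set of stacks with bottom spin $s$, with the factor $\nu(s)$ removed from the measure. Let $\mathcal H=L^2(\mathcal X_s)$, and let $e_s\in\mathcal H$ be the indicator of the stack of depth $0$, which is a unit vector. We define two families of operators on $\mathcal H$.
\begin{itemize}
\item For $r\in S$, let $E_r$ be the compression of $\sum_{a\ge0}T^a$ to the states whose face stack is $(r)$ and whose vertex stack is in $\mathcal X_s$. It is bounded because $\|T\|<1$, and it is self-adjoint and positivity preserving.
\item For $r\in S$ and $y>0$, let $B_{y,r}$ be the multiplication by the bounded function
\[
\xi\longmapsto(2t)^{1/4}e^{-(y-h(\xi))/2}\,\one_{\{y>h(\xi)\}}\sqrt{J(s',r)},\qquad\text{where $s'$ is the top spin of $\xi$}.
\]
\end{itemize}
The weight of a move sees only the top of the face stack. So $E_r$ also describes the effect on the vertex stack of all paths that start at a given face stack with top spin $r$, never pop any of its entries, and return to it. Pushing $(y,r')$ on a face stack with top spin $r$ acts as $B_{y,r'}B_{y,r}$.

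Let $\beta=(r_0,y_1,r_1,\dots,y_p,r_p)$. Let $G(\beta)$ be the value of $\sum_aT^a\Omega$ at the state with vertex stack $(s)$ and face stack $\beta$. Decomposing a path that ends at this state at the times when the entries of $\beta$ are pushed, we get
\[
G(\beta)=\bigl\la e_s,\;E_{r_p}B_{y_p,r_p}\,B_{y_p,r_{p-1}}E_{r_{p-1}}B_{y_{p-1},r_{p-1}}\cdots B_{y_1,r_0}E_{r_0}\,e_s\bigr\ra .
\]
Now cut a closed path at its marked time and reverse the second part. We obtain two paths of the kind just described, with the same $\beta$. Hence, for the marked maps whose root vertex has spin $s$, the face stack at the marked time has density $\nu(s)G(\beta)^2$ with respect to the measure on $\mathcal X$.

The square of a matrix element is a matrix element of the tensor square. This leads us to the space
\[
L^2\bigl((0,\infty);\mathcal H\otimes\mathcal H\bigr)=L^2(Y),\qquad Y=(0,\infty)\times\mathcal X_s\times\mathcal X_s,
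\]
on which we define
\begin{align*}
\Phi(y)&=\one_{\{y\le\Delta\}}\sum_{r\in S}\nu(r)\,(B_{y,r}E_re_s)^{\otimes2},\\
(LF)(y')&=\int_0^\infty\one_{\{|y-y'|\le\Delta\}}\sum_{r\in S}\nu(r)\,(B_{y',r}E_rB_{y,r})^{\otimes2}F(y)\,\mathrm dy .
\end{align*}
The function $\Phi$ is nonnegative and belongs to $L^2(Y)$. The operator $L$ is bounded, since its operator-valued kernel is uniformly bounded and vanishes for $|y-y'|>\Delta$. It is self-adjoint and positivity preserving, and it has range $\Delta$ for the coordinate $y$.

Expanding the definitions and comparing with the formula for $G$, we obtain the following interpretation. The quantity
\begin{equation}\label{interp}
\nu(s)\,\la\Phi,L^{p-1}\Phi\ra
\end{equation}
is the weight of the regular marked maps whose root vertex has spin $s$ and whose profile has $p$ terms. A condition on $y_i$ is imposed by inserting the corresponding indicator after $i-1$ applications of $L$.

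\medskip\noindent\textbf{Third step: the norm of $L$.} A map with $N$ edges has at most $2N$ markings. So \eqref{total} and \eqref{interp} give
\begin{equation}\label{bounded}
\|L^k\Phi\|^2=\la\Phi,L^{2k}\Phi\ra\le Cn^2\qquad\text{for every }k\ge0 .
\end{equation}
Let $Y_0=\bigcup_{k\ge0}\{L^k\Phi>0\}$, and let $\mathcal D$ be the linear span of the functions $F$ such that $0\le F\le L^k\Phi$ for some $k$. The space $\mathcal D$ is dense in $L^2(Y_0)$. It is stable under $L$, because $L$ preserves positivity. By \eqref{bounded}, $\sup_j\|L^jF\|<\infty$ for every $F\in\mathcal D$, so the spectral measure of $L$ at $F$ is supported on $[-1,1]$. It follows that $L$ maps $L^2(Y_0)$ into itself, with norm at most $1$. This space is also stable under multiplication by indicators, and we may apply Lemma~\ref{carne} to the restriction of $L$ to it.

\medskip\noindent\textbf{Fourth step: conclusion.} Fix $1\le i<j\le p\le n$ and an integer $m\in[0,n\Delta]$. Put $I=[m,m+1]$ and $\delta=D^3\sqrt{j-i}$. Consider the regular marked maps whose root vertex has spin $s$ and whose profile has $p$ terms, with $y_i\in I$ and $\operatorname{dist}(y_j,I)\ge\delta$. By \eqref{interp}, Lemma~\ref{carne} and \eqref{bounded}, their weight is
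\[
\nu(s)\,\bigl\la\one_{\{\operatorname{dist}(y,I)\ge\delta\}}L^{p-j}\Phi,\;L^{j-i}\one_{\{y\in I\}}L^{i-1}\Phi\bigr\ra\le Cn^2e^{-D^2/2}.
\]
Suppose that a map with $n$ edges satisfies (a), and that the profile of some corner of its root vertex violates the inequality in (c). This profile has at most $n$ terms and satisfies \eqref{regular}, so its terms are at most $n\Delta$. The corresponding marked map therefore belongs to one of the sets just considered.

We sum over $s,i,j,p,m$, and then use \eqref{toprob} and \eqref{reroot}. We find that the probability that (a) holds and (c) fails is at most $Cn^{21}\Delta\,e^{-D^2/2}$. Together with Lemma~\ref{degrees} and the first step, this completes the proof of Theorem~\ref{key}.\qed

\begin{thebibliography}{99}

\bibitem{AA} L. Addario-Berry and M. Albenque. The scaling limit of random simple triangulations and random simple quadrangulations. \emph{Ann. Probab.} 45 (2017), 2767--2825.

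\bibitem{AB} J. Ambj\o rn and T. Budd. Multi-point functions of weighted cubic maps. \emph{Ann. Inst. Henri Poincar\'e D} 3 (2016), 1--44.

\bibitem{ADJ} J. Ambj\o rn, B. Durhuus and T. Jonsson. \emph{Quantum Geometry}. Cambridge University Press, 1997.

\bibitem{BLG} J. Beltran and J.-F. Le Gall. Quadrangulations with no pendant vertices. \emph{Bernoulli} 19 (2013), 1150--1175.

\bibitem{Be} O. Bernardi. Bijective counting of tree-rooted maps and shuffles of parenthesis systems. \emph{Electron. J. Combin.} 14 (2007), R9.

\bibitem{BCD} A. Brandst\"adt, V. Chepoi and F. Dragan. Distance approximating trees for chordal and dually chordal graphs. \emph{J. Algorithms} 30 (1999), 166--184.

\bibitem{Ca} T. K. Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109 (1985), 399--405.

\bibitem{DG} J. Ding and E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374 (2020), 1877--1934.

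\bibitem{DoG} Y. Dourisboure and C. Gavoille. Tree-decompositions with bags of small diameter. \emph{Discrete Math.} 307 (2007), 2008--2029.

\bibitem{EPW} S. N. Evans, J. Pitman and A. Winter. Rayleigh processes, real trees, and root growth with re-grafting. \emph{Probab. Theory Related Fields} 134 (2006), 81--126.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978), 1--34.

\bibitem{LG} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013), 2880--2960.

\bibitem{LGL} J.-F. Le Gall and T. Leh\'ericy. Separating cycles and isoperimetric inequalities in the uniform infinite planar quadrangulation. \emph{Ann. Probab.} 47 (2019), 1498--1540.

\bibitem{LGP} J.-F. Le Gall and F. Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. \emph{Geom. Funct. Anal.} 18 (2008), 893--918.

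\bibitem{Le} T. Leh\'ericy. Uniform mixing time and bottlenecks in uniform finite quadrangulations. arXiv:2105.04975.

\bibitem{LT1} R. J. Lipton and R. E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36 (1979), 177--189.

\bibitem{LT2} R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9 (1980), 615--627.

\bibitem{Mi} G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013), 319--401.

\bibitem{Mu} R. C. Mullin. On the enumeration of tree-rooted maps. \emph{Canad. J. Math.} 19 (1967), 174--183.

\bibitem{O1} OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, github.com/openai/math, 2026.

\bibitem{O2} OpenAI. Brownian continuum random tree limits of finite Fortuin--Kasteleyn maps above four. Preprint, github.com/openai/math, 2026.

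\bibitem{St} B. Stufler. Non-bijective scaling limits and phase transitions of planar maps. arXiv:2608.21063.

\bibitem{Va} N. Th. Varopoulos. Long range estimates for Markov chains. \emph{Bull. Sci. Math.} 109 (1985), 225--252.

\end{thebibliography}

\end{document}
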